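\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bfA}{{\mathbf A}}
\newcommand{\bfB}{{\mathbf B}}
\newcommand{\bfE}{{\mathbf E}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
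\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Mod}{{\mathrm{Mod}}}
\newcommand{\Rep}{{\mathrm{Rep}}}
\newcommand{\Spec}{{\mathrm{Spec}}}
\newcommand{\Fil}{{\mathrm{Fil}}}
\newcommand{\gr}{{\mathrm{gr}}}
\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\red}{{\mathrm{red}}}
\newcommand{\cyc}{{\mathrm{cyc}}}
\newcommand{\bd}{{\mathrm{bd}}}
\newcommand{\inte}{{\mathrm{int}}}
\newcommand{\perf}{{\mathrm{perf}}}
\newcommand{\sss}{{\mathrm{ss}}}

\begin{document}
\title{Degenerations in the Emerton--Gee stack: weak admissibility and existence of limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which families of \'etale $(\varphi,\Gamma)$-modules in characteristic $p$ have a limit in the Emerton--Gee stack. A point over an algebraically closed valued field extends over the valuation ring if and only if it is weakly admissible, which means that finitely many Frobenius eigenvalues are integral. There is no hypothesis on the prime, the $p$-adic field, the rank or the weights. We deduce a purity theorem, and the finite generation of the ring of functions on the normalisation of any integral closed substack.

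Over discrete valuation rings we prove the criterion for every connected reductive group, and we show that the limit is unique up to semisimplification. It follows that the morphisms given by change of group with finite kernel, or by restriction to a finite extension, lift specialisations up to semisimplification.
\end{abstract}

\tableofcontents

\section{Introduction}
Fix a prime $p$ and a finite extension $K/\bQ_p$, and put $\bF=\overline{\bF}_p$. The Emerton--Gee stack $\calX_d$ classifies \'etale $(\varphi,\Gamma)$-modules of rank $d$. Its underlying reduced stack $\calX_{d,\red}$ is algebraic and of finite type, and its $\bF$-points are the continuous representations $G_K\to\GL_d(\bF)$ (cf.\ \cite[\S1.2]{EG23}).

This stack differs from a moduli space of representations of a group in one striking way: reducible objects can degenerate to irreducible ones, or to reducible ones with another restriction to inertia. These degenerations are forced by the weight part of Serre's conjecture. Emerton and Gee point out in \cite[\S1.4]{EG23} that they seem hard to understand explicitly, and they arrange their proofs so as to avoid them. In this paper we answer the basic question about them.
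\begin{center}
\emph{Given a family over a punctured curve, when does it have a limit, and which subobjects survive?}
\end{center}

\subsection{Degenerations for $\GL_d$}
Let $\Omega$ be a field containing $\bF$. An object $D\in\calX_d(\Omega)$ is a free module over a product of copies of $\Omega((T))$. Take the determinant of a matrix of $\varphi$, and multiply together the leading (that is, lowest order) coefficients of its components. This gives an element $\nu(D)\in\Omega^\times$ which does not depend on the basis. It is the Frobenius eigenvalue of $\det D$.

\begin{dfn}\label{dfn-wa}
Let $V$ be a valuation ring of $\Omega$. We call $D$ \emph{weakly admissible} if $\nu(D)\in V^\times$ and $\nu(D')\in V$ for every subobject $D'\subset D$. A \emph{model} of $D$ is an object of $\calX_d(V)$ with an isomorphism between its generic fibre and $D$.
\end{dfn}

By the Jordan--H\"older theorem, only finitely many elements $\nu(D')$ occur. Our main result is the following.

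\begin{thm}[Theorems \ref{main-dvr} and \ref{main-val}, Proposition \ref{survive}]\label{intro-1}
Assume that $V$ is a complete discrete valuation ring, or that $\Omega$ is algebraically closed. Then $D\in\calX_d(\Omega)$ has a model if and only if it is weakly admissible.

In the discrete case, a subobject $D'\subset D$ extends to a subobject of a given model, with projective quotient, if and only if $\nu(D')\in V^\times$.
\end{thm}

\begin{exam}
Suppose that $D$ has a unique composition series $D_1\subset\cdots\subset D_d$, with quotients of rank one and eigenvalues $\nu_1,\dots,\nu_d$. Such maximally nonsplit objects are dense in every irreducible component of $\calX_{d,\red}$ (cf.\ \cite[\S5.5]{EG23}). Then $D$ has a limit exactly when
\[
\nu_1,\ \ \nu_1\nu_2,\ \ \dots,\ \ \nu_1\cdots\nu_{d-1}\in V\qquad\text{and}\qquad \nu_1\cdots\nu_d\in V^\times .
\]
The sizes of the extension classes play no role. Over a discrete valuation ring, the step $D_i$ fails to extend exactly when $\nu_1\cdots\nu_i$ tends to $0$.
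\end{exam}

Let us compare this with earlier work. Specialisations between $\bF$-points are determined in \cite[\S6.6]{EG23}; they preserve the semisimplification, so they do not see the phenomenon above. The irreducible components are described for $d=2$ in \cite{CEGS24}, and through local models for unramified $K$ and generic Serre weights in \cite{LLHLM23}. We know of no earlier criterion for the existence of limits in general. Theorem \ref{intro-1} is in the spirit of Langton's theorem for vector bundles \cite{Lan75}. The Harder--Narasimhan theory of \cite{LWE20} is a different one: it concerns lattices in an \'etale $\varphi$-module, and its slopes measure vanishing in the variable $T$.

The difficulty is that $\Omega((T))$ is much larger than $V((T))\otimes_V\Omega$. So one cannot begin with some lattice and improve it, as Langton does. We first choose a basis in which Frobenius has Laurent polynomial entries, and regard it as a module on the punctured open unit disc over the coefficient field. Near the boundary of the disc we apply Kedlaya's slope filtration theorem \cite{Ked08}. The main point is that a destabilising submodule at the boundary extends inwards and is meromorphic at the origin, where it contradicts weak admissibility. This use of Kedlaya's theorem follows the proofs by Berger \cite{Ber08} and Kisin \cite{Kis06} that weakly admissible filtered modules are admissible; see also \cite{Har11} in equal characteristic. We then restore the $\Gamma$-action, and pass to arbitrary valuations by quantifier elimination.

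The elements $\nu(D')$ do not depend on the valuation. For this reason the criterion has global consequences.

\begin{thm}[Theorems \ref{purity} and \ref{fg}]\label{intro-2}
\begin{enumerate}
\item Let $S$ be a normal variety over $\bF$ and $D\in\calX_d(\bF(S))$. If $D$ has a limit along every prime divisor of $S$, possibly after a field extension, then $D$ extends Zariski locally over an alteration of $S$.
\item Let $\widetilde\calZ$ be the normalisation of an integral closed substack of $\calX_{d,\red}\otimes\bF$. Then the $\bF$-algebra $\calO(\widetilde\calZ)$ is finitely generated, and $\widetilde\calZ\to\Spec\,\calO(\widetilde\calZ)$ is surjective.
\end{enumerate}
\end{thm}

For non-Steinberg irreducible components, global functions were related to mod $p$ Hecke algebras by Lee \cite{Lee24}. Part (2) applies to closed substacks of any dimension.

\subsection{Degenerations for reductive groups}
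Let $G$ be a connected reductive group over $\bF$ and let $\calX_G=\calX_{K,G}$ be the stack of \'etale $(\varphi,\Gamma)$-modules with $G$-structure (cf.\ \cite{Lin23}, \cite{Min24}). Weak admissibility is now defined through parabolic reductions and dominant characters (Definition \ref{dfn-wa-G}).

\begin{thm}[Propositions \ref{wa-G} and \ref{unique}, Theorem \ref{main-G}]\label{intro-3}
Let $L=\kappa((u))$ with $\kappa\supset\bF$ perfect, and let $D\in\calX_G(L)$. The following are equivalent.
\begin{enumerate}
\item $D$ extends over the valuation ring of a finite extension of $L$.
\item $D$ is weakly admissible.
\item $D(W)$ is weakly admissible for one representation $W$ of $G$ with finite kernel.
\end{enumerate}
If $\kappa=\bF$, all limits of $D$ have the same semisimplification.
\end{thm}

No condition on $p$ is needed. Instability flags and points of Bruhat--Tits buildings need not be rational over imperfect fields, and this usually excludes small primes. Here the Frobenius structure itself removes the inseparability (Lemma \ref{descent}).

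As an application we obtain an analogue of the theorem of Vinberg \cite{Vin96} and Martin \cite{Mar03} that an inclusion of reductive groups induces a finite, and hence closed, map of character varieties.

\begin{thm}[Theorem \ref{closed}]\label{intro-4}
Let $\iota:H\to G$ be a homomorphism of connected reductive groups with finite kernel, and let $K'/K$ be finite. Let $\calZ\subset\calX_{K,H,\red}$ be an integral closed substack. If $\bar\rho:G_{K'}\to G(\bF)$ lies in the closure of the image of $\calZ$ in $\calX_{K',G}$, then there is $\bar r\in\calZ(\bF)$ with $(\iota\circ\bar r|_{G_{K'}})^{\sss}\cong\bar\rho^{\,\sss}$.
\end{thm}

For instance, an irreducible representation which is a limit of a family of tensor products is itself a tensor product, with factors of the same ranks.

\begin{rmk}
Our results decide whether the limit exists and which subobjects extend, and they show that its semisimplification is well defined. They do not give a closed formula for this semisimplification.
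\end{rmk}

\section{Degenerations for $\GL_d$}
All coefficient rings are $\bF$-algebras, and all stacks are restricted to such rings. Let $K_{\cyc}/K$ be the cyclotomic $\bZ_p$-extension, with Galois group $\Gamma$ and field of norms $\bfE_K=k_\infty((T))$. Put $f=[k_\infty:\bF_p]$ and $q=p^f$. For a coefficient ring $R$ we have
\[
\bfA_R=(k_\infty\otimes_{\bF_p}R)((T))=\prod_{i\in\bZ/f}R((T)).
\]
The operators $\varphi$ and $\gamma\in\Gamma$ are $R$-linear. The first permutes the factors cyclically and sends $T$ to $T^p$. The second permutes the factors and, in each of them, substitutes an element of $T\bF[[T]]^\times$ for $T$.

An \'etale $\varphi$-module is a finite projective $\bfA_R$-module $M$ with an isomorphism $\varphi^*M\cong M$. An \'etale $(\varphi,\Gamma)$-module has in addition a commuting semilinear $\Gamma$-action, continuous for the $T$-adic topology. We write $\Mod^{\varphi,\Gamma}(\bfA_R)$ for their category. We use from \cite[Theorem 1.2.1 and \S3.4]{EG23} that $\calX_{d,\red}$ is an algebraic stack of finite type, and that the diagonal of $\calX_d$ is affine and of finite presentation.

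Let $\sigma$ be the $R$-linear endomorphism $T\mapsto T^q$ of $R((T))$, and define \'etale $\sigma$-modules over $R((T))$ in the same way. If $e_0$ is the idempotent of the factor $i=0$, then $M\mapsto(e_0M,\varphi^f)$ is an exact tensor equivalence from \'etale $\varphi$-modules to \'etale $\sigma$-modules. We pass freely between the two.

When $R=\Omega$ is a field, these categories are abelian, their objects have finite length, and every stable submodule is a subobject. The element $\nu(D)$ is the leading coefficient of the determinant of $\sigma$ on $e_0D$. It is independent of the basis because $\sigma(b)/b$ has leading coefficient $1$ for each $b\in\Omega((T))^\times$. It is multiplicative in short exact sequences. We use Definition \ref{dfn-wa} for $\varphi$-modules and $\sigma$-modules as well. We will often use the identity
\begin{equation}\label{product}
\sigma(\beta)/\beta=b^{-1}\qquad\text{for } b\in1+TR[[T]]\text{ and }\beta=\prod_{k\geq0}\sigma^k(b).
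\end{equation}

\subsection{Models over a discrete valuation ring}
Let $\calO$ be a complete discrete valuation ring with uniformiser $u$, fraction field $L$ and valuation $v$. The ring $\calO((T))$ is a principal ideal domain, so models over $\calO$ are free. We regard a model as a submodule of its generic fibre. Put $\bfB=\bfA_{\calO}[1/u]$, the subring of $\bfA_L$ of series with bounded coefficients.

We begin with the recursion behind the finiteness of Hom functors in \cite[\S5.4]{EG21}.

\begin{lem}\label{recursion}
Let $V$ be a subring of a field $\Omega$, let $h\geq0$ and let $\Psi\in T^{-h}M_n(V[[T]])$. Suppose that $x=\sum x_iT^i\in\Omega((T))^n$ satisfies $x=\Psi\sigma(x)$. Then the entries of all the $x_i$ lie in the $V$-module generated by the entries of the $x_j$ with $j\leq h$. The same holds for $\varphi$ over $\bfA_\Omega$.
\end{lem}
\begin{proof}
The equation expresses $x_i$ linearly over $V$ in terms of the $x_j$ with $qj\leq i+h$ (or $pj\leq i+h$ in the case of $\varphi$). If $i>h$, this forces $j<i$.
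\end{proof}

\begin{lem}\label{ff}
Let $M_1,M_2$ be \'etale $\varphi$-modules over $\bfA_{\calO}$ with generic fibres $D_1,D_2$.
\begin{enumerate}
\item We have $\Hom_\varphi(M_1,M_2)[1/u]=\Hom_\varphi(D_1,D_2)$.
\item Every $\varphi$-equivariant $\bfB$-linear map $M_1[1/u]\to M_2[1/u]$ has projective cokernel. A complex of such maps is exact if it becomes exact over $\bfA_L$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply Lemma \ref{recursion} to a $\varphi$-invariant vector of $D_1^\vee\otimes D_2$. It shows that the coefficients are bounded.

For (2), we work with $\sigma$-modules. The ring $\calO((T))[1/u]$ is a principal ideal domain, and by Weierstrass preparation its proper quotients are finite over $L$. It is free of rank $q$ over itself via $\sigma$. The torsion submodule $Q$ of the cokernel satisfies $\sigma^*Q\cong Q$. Hence $q\dim_LQ=\dim_LQ$, and $Q=0$. So all images and kernels in a complex of such maps are direct summands. Its cohomology is therefore projective and commutes with base change.
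\end{proof}

If a $\varphi$-module $D$ over $\bfA_L$ has a model $M$, then by (1) the $\bfB$-submodule
\[
D^{\bd}:=M[1/u]\subset D
\]
is independent of $M$. Its formation is functorial, exact and compatible with tensor products.

Next we prove that weak admissibility is necessary.

\begin{prop}\label{necessary}
Let $M$ be an \'etale $\varphi$-module over $\bfA_{\calO}$, and let $\Omega/L$ be an extension of real-valued fields. Then $M\otimes\bfA_\Omega$ is weakly admissible as a $\varphi$-module.
\end{prop}
\begin{proof}
Let $\Phi\in\GL_d(\calO((T)))$ be a matrix of $\sigma$. Its determinant lies in $T^{\bZ}\calO[[T]]^\times$, so $\nu(M\otimes\bfA_\Omega)$ is a unit. Let $D'$ be a subobject of rank $r>0$ and put $c=\nu(D')$. By \eqref{product}, the line $\bigwedge^re_0D'$ has a generator $w$ with
\[
w=c^{-1}T^{-m}\Psi\sigma(w),\qquad \Psi=\textstyle\bigwedge^r\Phi,
\]
for some $m\in\bZ$. Suppose that $|c|>1$. By Lemma \ref{recursion}, the supremum $\|w\|$ of the absolute values of the coefficients of $w$ is finite. The equation gives $\|w\|\leq|c|^{-1}\|w\|$, which is impossible.
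\end{proof}

\subsection{Passage to the Robba ring}
The goal of this subsection is the converse for $\varphi$-modules.

\begin{prop}\label{sufficient}
Every weakly admissible \'etale $\sigma$-module over $L((T))$ has a model over $\calO((T))$.
\end{prop}

For $0\leq s<1$, let $\calR_s$ be the ring of Laurent series over $L$ which converge on $s<|T|<1$. The Robba ring is $\calR=\bigcup_s\calR_s$. Let $\calR^+$ be the ring of functions on the open unit disc. Note that $\calR^+[1/T]$ is a subring of both $\calR$ and $L((T))$. Let $\calR^{\inte}\subset\calR^{\bd}\subset\calR$ be the subrings of series with integral and with bounded coefficients.

We recall from \cite[\S1.1]{Ked08} that $\calR$ is a B\'ezout domain and that $\calR^\times=\calR^{\bd}\setminus\{0\}$. The ring $\calR^{\inte}$ is a discrete valuation ring with uniformiser $u$ and fraction field $\calR^{\bd}$, and we denote its valuation by $v$. A $\sigma$-module over $\calR$ is a finite free module $N$ with $\sigma^*N\cong N$. Its degree is the valuation of the determinant of $\sigma$. It is called \'etale if $\sigma$ has a matrix in $\GL_d(\calR^{\inte})$. We need the following consequence of the slope filtration theorem, which Kedlaya proves over complete discretely valued fields of any characteristic.

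\begin{thm}[{\cite[Theorem 1.7.1]{Ked08}}]\label{kedlaya}
A $\sigma$-module of degree $0$ over $\calR$ either is \'etale or has a saturated $\sigma$-submodule of negative degree.
\end{thm}

We also use Lazard's theorem \cite{Laz62}: over the discretely valued field $L$, every effective divisor on the punctured open unit disc is the divisor of an element of $\calR_0$.

\begin{lem}\label{polynomial}
Every \'etale $\sigma$-module over $L((T))$ has a basis in which the matrix of $\sigma$ lies in $\GL_d(L[T^{\pm1}])$.
\end{lem}
\begin{proof}
Let $\Phi$ be a matrix of $\sigma$. Rescaling one basis vector by \eqref{product}, we may assume $\det\Phi=cT^m$ with $c\in L^\times$. Choose $h\geq0$ with $\Phi^{\pm1}\in T^{-h}M_d(L[[T]])$, and choose $N>2h$. The matrix $\Phi$ is a product of elementary matrices and $\mathrm{diag}(cT^m,1,\dots,1)$. Truncating the entries of the elementary matrices far enough, we obtain $\Phi'\in\GL_d(L[T^{\pm1}])$ with $\Phi'\Phi^{-1}\in1+T^NM_d(L[[T]])$.

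The map $U\mapsto\Phi'\sigma(U)\Phi^{-1}$ preserves $1+T^NM_d(L[[T]])$. It is a $T$-adic contraction there, because $qk-2h>k$ for $k\geq N$. Its fixed point satisfies $U^{-1}\Phi'\sigma(U)=\Phi$.
\end{proof}

The next lemma is the key step. It transports a stable line from the boundary of the disc to the origin.

\begin{lem}\label{inwards}
Let $\Psi\in\GL_n(L[T^{\pm1}])$. Let $w\in\calR^n$ generate a direct summand of rank one, and suppose that $\Psi\sigma(w)=aw$ with $a\in\calR^\times$. Then some $w'\in\calR^\times w$ has entries in $\calR^+[1/T]$ and satisfies
\[
\Psi\sigma(w')=cT^mw'
\]
with $m\in\bZ$, $c\in L^\times$ and $v(c)=v(a)$.
\end{lem}
\begin{proof}
\textbf{Step 1:} \emph{$\calR w\cap\calR_s^n\neq0$ for every $s\in(0,1)$.} This holds for $s$ close to $1$, so it suffices to pass from $s$ to $s^q$. Let $x=bw$ be a nonzero element of $\calR_s^n$, with $b\in\calR$. Sorting exponents modulo $q$, we have unique expressions
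\[
\Psi^{-1}x=\sum_{j=0}^{q-1}T^j\sigma(x_j),\qquad ba^{-1}=\sum_{j=0}^{q-1}T^j\sigma(b_j)
\]
with $x_j\in\calR_{s^q}^n$ and $b_j\in\calR$. Since $\Psi^{-1}x=ba^{-1}\sigma(w)$, uniqueness gives $x_j=b_jw$. At least one $x_j$ is nonzero.

\textbf{Step 2:} \emph{extension to the punctured disc.} We may assume that the first coordinate $w_1$ is nonzero. By Step 1, the ratios $w_i/w_1$ extend to meromorphic functions on $0<|T|<1$. By Lazard's theorem there is $g\in\calR_0$ whose divisor is the supremum of their polar divisors. The vector $w'=(gw_i/w_1)_i$ lies in $\calR_0^n$ and vanishes nowhere. As $\calR w$ is a direct summand, $w'=bw$ for some $b\in\calR$. This $b$ has no zeros near the boundary, so it is a unit.

The vector $\Psi\sigma(w')$ also vanishes nowhere, and it is proportional to $w'$. Thus $\Psi\sigma(w')=a'w'$ with $a'\in\calR_0^\times$. We have $a'=a\sigma(b)/b$, so $v(a')=v(a)$. As $a'$ has no zeros, one monomial $cT^m$ of $a'$ strictly dominates all the others at every radius in $(0,1)$. This means that $a'\in cT^m(1+T\calO[[T]])$, and in particular $v(c)=v(a)$. By \eqref{product} over $\calO$, we can rescale $w'$ so that $a'=cT^m$.

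\textbf{Step 3:} \emph{$w'$ is meromorphic at the origin.} Let $\ell(t)$ be the logarithm of the supremum norm of $w'$ at radius $e^{-t}$. We have $\sigma(w')=cT^m\Psi^{-1}w'$, and the matrix on the right has Laurent polynomial entries. So there is $C\geq0$ with $\ell(qt)\leq\ell(t)+Ct$ for all $t\geq1$. Hence $\ell(q^k)\leq\ell(1)+Cq^k$. The coefficient $w'_{-i}$ of $T^{-i}$ therefore satisfies
\[
\log|w'_{-i}|+iq^k\leq\ell(1)+Cq^k\qquad\text{for all }k\geq0.
\]
It follows that $w'_{-i}=0$ for $i>C$.
\end{proof}

\begin{lem}\label{factor}
Every $U\in\GL_d(\calR)$ is a product $U_+U_b$ with $U_+\in\GL_d(\calR^+)$ and $U_b\in\GL_d(\calR^{\bd})$.
\end{lem}
\begin{proof}
Choose $s\in|L^\times|^{\bQ}$, $s<1$, such that $U^{\pm1}$ converge on $s\leq|T|<1$. Use $U$ to glue the trivial bundles on the affinoids $|T|\leq s$ and $|T|\geq s$ of $\bP^1_L$. By rigid GAGA and Grothendieck's splitting theorem, the result is a sum of line bundles. So on $|T|=s$ we have $U=U_+\Delta U_-$, where $U_+$ is invertible on $|T|\leq s$, $U_-$ is invertible on $|T|\geq s$, and $\Delta$ is a diagonal matrix of powers of $T$.

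Put $U_b=\Delta U_-$. It lies in $\GL_d(\calR^{\bd})$, because a power series in $T^{-1}$ converging on $|T|\geq s$ has bounded coefficients. The identity $U_+=UU_b^{-1}$ shows that $U_+^{\pm1}$ converge on the whole open disc.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sufficient}]
Let $D$ be weakly admissible, and choose a matrix $\Phi$ as in Lemma \ref{polynomial}. Then $\det\Phi=\nu(D)T^m$ for some $m$, so $\Phi$ defines a $\sigma$-module $D_{\calR}$ of degree $0$ over $\calR$.

Suppose that $D_{\calR}$ has a saturated $\sigma$-submodule $N$ of rank $r$ and negative degree. As $\calR$ is B\'ezout, $N$ is a free direct summand. Apply Lemma \ref{inwards} to $\Psi=\bigwedge^r\Phi$ and a generator $w$ of $\bigwedge^rN$. The resulting vector $w'$ satisfies the Pl\"ucker relations, and its entries lie in $L((T))$. It defines an $r$-dimensional $\sigma$-stable subspace $D'\subset D$ with $v(\nu(D'))=\deg N<0$. This contradicts weak admissibility.

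By Theorem \ref{kedlaya}, there is $U\in\GL_d(\calR)$ with $\Phi_0:=U^{-1}\Phi\sigma(U)\in\GL_d(\calR^{\inte})$. Write $U=U_+U_b$ as in Lemma \ref{factor}, and put
\[
\Phi_1:=U_+^{-1}\Phi\,\sigma(U_+)=U_b\Phi_0\,\sigma(U_b)^{-1}.
\]
The first expression shows that $\Phi_1$ is a matrix of $\sigma$ on $D$. The two expressions together show that $\Phi_1^{\pm1}$ have entries in $\calR^+[1/T]\cap\calR^{\bd}=\calO((T))[1/u]$.

Now put $\Lambda=U_b(\calR^{\inte})^d$ and $M=\Lambda\cap\calO((T))[1/u]^d$. Since $\calO((T))/u^n=\calR^{\inte}/u^n$ for all $n$, the module $M$ is finite free over $\calO((T))$, with
\[
M[1/u]=\calO((T))[1/u]^d\qquad\text{and}\qquad M\otimes\calR^{\inte}=\Lambda .
\]
The span of $\Phi_1\sigma(M)$ has the same two properties, because $\Phi_1\sigma(U_b)=U_b\Phi_0$. So it equals $M$, and $M$ is a model of $D$.
\end{proof}

\subsection{The $\Gamma$-action}
\begin{thm}\label{main-dvr}
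An object $D\in\calX_d(L)$ has a model over $\calO$ if and only if it is weakly admissible.
\end{thm}
\begin{proof}
Necessity follows from Proposition \ref{necessary}. Assume that $D$ is weakly admissible.

We first show that the underlying $\varphi$-module is weakly admissible. On $\varphi$-submodules, the function $\deg=v\circ\nu$ takes finitely many values and satisfies
\[
\deg(D'+D'')+\deg(D'\cap D'')=\deg D'+\deg D''.
\]
So there is a unique largest $\varphi$-submodule of minimal degree. An element $\gamma\in\Gamma$ permutes the $\varphi$-submodules, and changes $\nu$ at most by a factor in $\bF^\times$. Hence this largest submodule is $\Gamma$-stable, and the minimal degree is nonnegative.

By Proposition \ref{sufficient}, the $\varphi$-module $D$ has a model $M$. Each $\gamma M$ is another such model, so $\gamma M\subset D^{\bd}$. Let $\Phi\in\GL_d(\bfA_{\calO})$ and $C_\gamma\in\GL_d(\bfA_L)$ be the matrices of $\varphi$ and $\gamma$ in a basis of $M$. They satisfy
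\[
C_\gamma=\Phi\,\varphi(C_\gamma)\,\gamma(\Phi)^{-1}.
\]
Let $h$ bound the pole orders of $\Phi^{\pm1}$, and hence those of all the $\gamma(\Phi)^{-1}$. By continuity, $C_\gamma\equiv1\bmod T^{2h+1}$ for $\gamma$ in an open subgroup of $\Gamma$. For these $\gamma$, Lemma \ref{recursion} shows that $C_\gamma$ has entries in $\bfA_{\calO}$. So this subgroup stabilises $M$.

Therefore $M'=\sum_\gamma\gamma M$ is a finite sum inside $D^{\bd}$, and it is free of rank $d$ over $\bfA_{\calO}$. The map $\varphi^*M'\to M'$ is surjective, hence bijective. The action of $\Gamma$ on $M'$ is continuous, since the topology of $M'$ is induced from $D$. So $M'$ is a model.
\end{proof}

\begin{prop}\label{survive}
Let $M$ be a model of $D\in\calX_d(L)$. A subobject $D'\subset D$ is the generic fibre of a subobject of $M$ with projective quotient if and only if $\nu(D')\in\calO^\times$.
\end{prop}
\begin{proof}
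The condition is necessary by Proposition \ref{necessary}. If it holds, then $D'$ is weakly admissible, so it has a model. By Lemma \ref{ff}, $D'^{\bd}$ is a direct summand of the $\bfB$-module $D^{\bd}$. Put $M'=M\cap D'^{\bd}$. Then $M/M'$ is torsion free, hence free. The surjection $\varphi^*(M/M')\to M/M'$ is bijective, so $M'$ is \'etale as well.
\end{proof}

\subsection{Arbitrary valuation rings}
We now show that both sides of Theorem \ref{main-dvr} are governed by data of finite type.

\begin{lem}\label{constructible}
Let $Y$ be a scheme of finite type over $\bF$ and $\calD\in\calX_d(Y)$. For $1\leq r\leq d$ there is a constructible subset $E_r\subset Y\times\bG_m$ such that, for every algebraically closed field $\Omega\supset\bF$,
\[
E_r(\Omega)=\{(y,\nu(D')):\ y\in Y(\Omega),\ D'\subset\calD_y\text{ a subobject of rank }r\}.
\]
\end{lem}
\begin{proof}
By Noetherian induction we may assume that $Y=\Spec(R)$ is integral, and we may shrink it. A nonzero element of the domain $R((T))$ becomes a unit once its leading coefficient is inverted in $R$. So we may assume that $\calD$ is free. Let $\Psi$ be the matrix of $\sigma$ on $\bigwedge^re_0\calD$, and let $h\geq0$ bound the pole orders of $\Psi^{\pm1}$.

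Rescaling by powers of $T$ and by \eqref{product}, we see that $\calD_y$ has a subobject of rank $r$ with $\nu=c$ if and only if, for some $0\leq m<q$, there is a nonzero $w\in\bigwedge^re_0\calD_y$ such that:
\begin{enumerate}
\item $\Psi\sigma(w)=cT^mw$;
\item $w$ satisfies the Pl\"ucker relations;
\item $\gamma(\tilde w)\wedge\tilde w=0$ in $\bigwedge^2(\bigwedge^r\calD_y)$ for all $\gamma\in\Gamma$, where $\tilde w=\sum_{i=0}^{f-1}\varphi^i(w)$.
\end{enumerate}
Condition (1) gives $(q-1)\ord_T(w)\geq m-h$, so $\ord_T(w)\geq-h$. As in Lemma \ref{recursion}, it expresses every coefficient of $w$ as a universal $R[c^{-1}]$-linear function of the coefficients of $T^{-h},\dots,T^{h+m}$. After this substitution, conditions (1)--(3) are polynomial equations over $R[c^{\pm1}]$ in finitely many variables. The condition $w\neq0$ says that these variables are not all zero. We conclude by Chevalley's theorem.
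\end{proof}

From now on, fix a smooth surjection $Y\to\calX_{d,\red}$ with $Y$ affine of finite type, and let $\calD$ be the corresponding object. A valuation ring $V$ with algebraically closed fraction field is reduced and strictly henselian. So every object of $\calX_d(V)$ comes from $Y(V)$.

\begin{thm}\label{main-val}
Let $V$ be a valuation ring with algebraically closed fraction field $\Omega\supset\bF$. An object of $\calX_d(\Omega)$ has a model over $V$ if and only if it is weakly admissible.
\end{thm}
\begin{proof}
There is nothing to prove if $V=\Omega$, so we assume that the valuation is nontrivial. The scheme $I=Y\times_{\calX_d}Y$ is affine of finite type. For $y\in Y(\Omega)$, the object $\calD_y$ has a model if and only if some point of $I(\Omega)$ has first projection $y$ and second projection in $Y(V)$. This is a first order condition on $y$ in the language of valued fields with constants from $\bF$. By Lemma \ref{constructible}, so is the weak admissibility of $\calD_y$. Hence the theorem is a single sentence in this language.

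Algebraically closed nontrivially valued fields admit quantifier elimination \cite{Rob56}, and $\bF$ has only the trivial valuation. So all such fields containing $\bF$ satisfy the same sentences with constants from $\bF$. We may therefore take $\Omega$ to be an algebraic closure of $\bF((u))$.

Then any $y\in Y(\Omega)$ is defined over a finite extension $L$ of $\bF((u))$. If $\calD_y$ is weakly admissible over $\Omega$, it is so over $L$, and Theorem \ref{main-dvr} gives a model. Conversely, a model over $V$ comes from $Y(\calO_L)$ for some such $L$, and Proposition \ref{necessary} applies.
\end{proof}

We record a tensor product theorem and a semistable reduction theorem.

\begin{cor}\label{tensor}
Let $(\Omega,V)$ be as in Theorem \ref{main-val}, with valuation $v$.
\begin{enumerate}
\item Weakly admissible objects are closed under direct sums, tensor products and duals.
\item Every $D\in\calX_d(\Omega)$ has a unique filtration whose graded pieces have strictly increasing slopes $v(\nu)/\mathrm{rank}$, and acquire models after twisting by objects of rank one.
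\end{enumerate}
\end{cor}
\begin{proof}
Part (1) holds because these operations can be performed on models. For (2), take the Harder--Narasimhan filtration for the additive function $v\circ\nu$. Let $k$ be the residue field of $K$. The rank one objects with $\varphi(e)=ae$ and $\gamma(e)=e$, for $a\in(k\otimes_{\bF_p}\Omega)^\times$, realise every value of $\nu$. So an object is semistable if and only if one of its twists is weakly admissible.
\end{proof}

\subsection{Purity and finite generation}
For $D$ over an algebraically closed field $\Omega$, consider the finite set
\[
\Xi(D)=\{\nu(D'):D'\subset D\}\cup\{\nu(D)^{-1}\}\subset\Omega^\times .
\]
Theorem \ref{main-val} says that $D$ has a model over $V$ if and only if $\Xi(D)\subset V$. This set does not change under extensions of algebraically closed fields. Indeed, the fibres of the sets $E_r$ of Lemma \ref{constructible} are constructible subsets of $\bG_{m,\Omega}$ with finitely many $\Omega$-points, so they are finite.

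\begin{thm}\label{purity}
Let $S$ be a normal variety over $\bF$, let $\Omega$ be an algebraic closure of $\bF(S)$, and let $D\in\calX_d(\bF(S))$. Suppose that for each point $s\in S$ of codimension one, $D_\Omega$ has a model over some valuation ring of $\Omega$ dominating $\calO_{S,s}$. Then there are an alteration $S'\to S$ and an open cover $S'=\bigcup U_j$ such that $D_{\bF(S')}$ extends over each $U_j$.
\end{thm}
\begin{proof}
The set $\Xi(D_\Omega)$ is stable under $\Aut(\Omega/\bF(S))$, and this group acts transitively on the valuation rings dominating $\calO_{S,s}$. So its elements are integral over each $\calO_{S,s}$. As $S$ is normal, their minimal polynomials have coefficients in $\calO(S)$. By Theorem \ref{main-val}, $D_\Omega$ has a model over every valuation ring $V\subset\Omega$ with a centre on $S$.

Such a model comes from $Y(V)$, so it is defined over a finitely generated $\bF$-subalgebra of $V$. The Riemann--Zariski space of these $V$ is quasi-compact. Hence finitely many of the subalgebras, say $R_1,\dots,R_n$, have the property that every $V$ contains one of them. Choose a finite extension $F'$ of $\bF(S)$ which contains the $R_j$, and over which the generic fibres of the $n$ families become isomorphic to $D$. Choose an alteration $S'\to S$ with function field $F'$ on which fixed generators of all the $R_j$ define morphisms to $\bP^1$. Let $U_j$ be the locus where the generators of $R_j$ are regular. Then $D_{F'}$ extends over $U_j$. Every point of $S'$ is the centre of some $V$, so the $U_j$ cover $S'$.
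\end{proof}

\begin{thm}\label{fg}
Let $\calZ\subset\calX_{d,\red}$ be an integral closed substack with normalisation $\widetilde\calZ$. Then $\calO(\widetilde\calZ)$ is a finitely generated $\bF$-algebra, and $\widetilde\calZ\to\Spec\,\calO(\widetilde\calZ)$ is surjective.
\end{thm}
\begin{proof}
Choose a smooth morphism $U\to\widetilde\calZ$ with $U$ integral and affine. Let $\Omega$ be an algebraic closure of $\bF(U)$, and let $D\in\calX_d(\Omega)$ be the corresponding object. The field $F_0$ of rational functions on $\widetilde\calZ$ consists of the elements of $\bF(U)$ whose two pullbacks agree at the generic points of $U\times_{\widetilde\calZ}U$. It is finitely generated over $\bF$.

As $\Xi(D)$ is stable under $\Aut(\Omega/\bF(U))$, for large $n$ the polynomial
\[
Q(X)=\prod_{c\in\Xi(D)}(X-c)^{p^n}
\]
has coefficients in $\bF(U)$. The set $\Xi$ is invariant under isomorphisms and under extensions of algebraically closed fields. So $Q\in F_0[X]$, and any other choice of $U$ gives the same polynomial for the same large $n$. Let $H\subset F_0$ be the $\bF$-algebra generated by its coefficients. A valuation ring of $\Omega$ contains $H$ if and only if it contains $\Xi(D)$.

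We claim that $\calO(\widetilde\calZ)$ is the integral closure of $H$ in $F_0$; this is finite over $H$. The object $D$ has a model over every valuation ring of $\Omega$ which contains $\calO(U)$. By Theorem \ref{main-val} and the normality of $U$, we get $H\subset\calO(U)$. This holds for every choice of $U$. So $\calO(\widetilde\calZ)$ contains $H$, and by normality it contains the integral closure of $H$ in $F_0$.

Conversely, let $V\subset\Omega$ be a valuation ring containing $H$. By Theorem \ref{main-val}, $D$ extends to a morphism $\Spec(V)\to\calX_{d,\red}$. It factors through the closed substack $\calZ$. Since $\widetilde\calZ\to\calZ$ is finite, it lifts to a morphism $\Spec(V)\to\widetilde\calZ$ extending the given $\Omega$-point. Thus $\calO(\widetilde\calZ)\subset V$. Intersecting over all $V$ proves the claim.

Finally, any prime ideal of $\calO(\widetilde\calZ)$ is the centre of such a $V$. The closed point of $\Spec(V)$ then gives a point of $\widetilde\calZ$ above it.
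\end{proof}

\section{Degenerations for reductive groups}
Let $G$ be a connected reductive group over $\bF$. Fix a maximal torus $\mathsf T$, a Borel subgroup containing it, and a Weyl-invariant positive definite integral form on $X_*(\mathsf T)$. Let $\Rep(G)$ be the category of finite-dimensional algebraic representations over $\bF$.

An object of $\calX_G(R)$ is an exact $\bF$-linear tensor functor $D:\Rep(G)\to\Mod^{\varphi,\Gamma}(\bfA_R)$. By the Tannakian description of torsors (cf.\ \cite{Saa72}, \cite{Bro13}), it has an underlying $G$-torsor $\calP$ over $\bfA_R$ with commuting semilinear actions of $\varphi$ and $\Gamma$. Continuity can be tested on one faithful representation. So $\calX_G$ is the restriction to $\bF$-algebras of the stack attached in \cite{Min24} to the split model of $G$ over $\bZ_p$.

For a standard parabolic subgroup $P$, a \emph{$P$-reduction} $D_P$ of $D$ is a section of $\calP/P$ invariant under $\varphi$ and $\Gamma$. A character $\chi$ of $P$ then gives an object $D_P(\chi)$ of rank one.

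\begin{dfn}\label{dfn-wa-G}
Let $V$ be a valuation ring with algebraically closed fraction field $\Omega$. We call $D\in\calX_G(\Omega)$ \emph{weakly admissible} if $\nu(D_P(\chi))\in V$ for every standard parabolic $P\subseteq G$, every $P$-reduction $D_P$ and every dominant character $\chi$ of $P$. An object over a complete discretely valued field $L$ is called weakly admissible if it becomes so over $\overline L$.
\end{dfn}

For $G=\GL_d$ this agrees with Definition \ref{dfn-wa}. Over $L$, this uses Theorem \ref{main-dvr} and Proposition \ref{necessary}.

\subsection{Descent along Frobenius}
Let $\kappa\supset\bF$ be a perfect field and put $F=\bfA_\kappa$, a product of $f$ fields. Let $F^{\perf}\subset\overline F$ be the products of their perfect closures and of their algebraic closures. As $\kappa$ is perfect, $\varphi$ extends to an automorphism of $F^{\perf}$, and $F^{\perf}=\bigcup_n\varphi^{-n}(F)$.

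Let $\Sigma$ be the group of automorphisms of $\overline F$ whose restriction to $F^{\perf}$ has the form $\varphi^n\gamma$ with $n\in\bZ$ and $\gamma\in\Gamma$. It is an extension of $\varphi^{\bZ}\times\Gamma$ by $\Aut(\overline F/F^{\perf})$. It acts $\kappa$-linearly, and it permutes the factors transitively.

Let $X$ be a separated $F$-scheme of finite type with a semilinear action of $\Gamma$ and a compatible isomorphism $\varphi^*X\cong X$. Then $\Sigma$ acts on $X(\overline F)$.

\begin{lem}\label{descent}
Every $\Sigma$-invariant point of $X(\overline F)$ lies in $X(F)$, and is invariant under $\varphi$ and $\Gamma$.
\end{lem}
\begin{proof}
By Galois descent, such a point $x$ lies in $X(F^{\perf})$. So it lies in $X(\varphi^{-n}(F))$ for some $n\geq0$. Then $x=\varphi^n(x)$ lies in $X(F)$.
\end{proof}

\subsection{Weak admissibility}
For a dominant cocharacter $\lambda$ of $\mathsf T$, let $P_\lambda$ be the associated standard parabolic subgroup. Let $\lambda^*$ be the rational character dual to $\lambda$ under the fixed form; it is a dominant rational character of $P_\lambda$. For $W\in\Rep(G)$, let $W_{\geq j}$ be the sum of the $\lambda$-weight spaces of weight at least $j$. It is stable under $P_\lambda$. We recall the theory of instability.

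\begin{thm}[{\cite[Theorem 3.4]{Kem78}, \cite[Proposition 1.12]{RR84}}]\label{kempf}
Let $C\supset\bF$ be algebraically closed. Let $w\in W\otimes C$ be a nonzero vector on which all homogeneous $G$-invariant polynomials of positive degree vanish. Consider triples $(\lambda,j,gP_\lambda)$ with $\lambda$ primitive and dominant, $j\in\bZ$, $g\in G(C)$ and $g^{-1}w\in W_{\geq j}\otimes C$.
\begin{enumerate}
\item There is a unique triple for which $j/\|\lambda\|$ is maximal.
\item For this triple there is a homogeneous polynomial $h$ of positive degree on $W_{\geq j}$ with $h(g^{-1}w)\neq0$, and with $h(bx)=\chi(b)h(x)$ for $b\in P_\lambda$, where $\chi$ is a positive multiple of $\lambda^*$.
\end{enumerate}
\end{thm}

Semi-invariants commute with field extension, so we may take $h$ to be defined over $\bF$. The next lemma adapts the argument of Ramanan and Ramanathan \cite{RR84}, with Lemma \ref{descent} supplying the rationality of the instability flag.

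\begin{lem}\label{line}
Let $\Omega$ be algebraically closed, $D\in\calX_G(\Omega)$ and $W\in\Rep(G)$. For every subobject $N\subset D(W)$ of rank one, there are a parabolic reduction $D_P$, a dominant character $\chi$ of $P$ and an integer $m>0$ such that $N^{\otimes m}\cong D_P(\chi)$.
\end{lem}
\begin{proof}
Take $\kappa=\Omega$ above, and trivialise $\calP$ over $\overline F$. Then $\tau\in\Sigma$ acts on $D(W)\otimes_F\overline F=W\otimes\overline F$ by $x\mapsto c_\tau\tau(x)$, for a cocycle $c_\tau\in G(\overline F)$. Let $w=(w_i)_{i\in\bZ/f}$ generate $N$. Each $c_\tau\tau(w)$ is a unit multiple of $w$.

Suppose that an invariant homogeneous polynomial of degree $m>0$ is nonzero on some $w_i$. It defines a nonzero morphism $N^{\otimes m}\to\bfA_\Omega$ between objects of rank one, which must be an isomorphism. We take $P=G$ and the trivial character.

Otherwise Theorem \ref{kempf} gives a triple $(\lambda_i,j_i,g_iP_{\lambda_i})$ for each $w_i$. By uniqueness, it is unchanged by scaling, and it is equivariant for $G$ and for $\bF$-linear isomorphisms of fields. Hence $\lambda=\lambda_i$ and $j=j_i$ are independent of $i$, and $(g_iP_\lambda)_i$ is a $\Sigma$-invariant point of $(\calP/P_\lambda)(\overline F)$. By Lemma \ref{descent}, it is a reduction $D_P$ with $P=P_\lambda$. We have $N\subset D_P(W_{\geq j})$, as one checks over $\overline F$. The polynomial $h$ attached to $w_0$, of degree $m$ say, defines a nonzero morphism $N^{\otimes m}\to D_P(\chi)$. This is again an isomorphism.
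\end{proof}

\begin{prop}\label{wa-G}
Let $V$ be a valuation ring with algebraically closed fraction field $\Omega$, and let $D\in\calX_G(\Omega)$. The following are equivalent.
\begin{enumerate}
\item $D$ is weakly admissible.
\item $D(W)$ is weakly admissible for every $W\in\Rep(G)$.
\item $D(W_0)$ is weakly admissible for some $W_0\in\Rep(G)$ with finite kernel.
\end{enumerate}
\end{prop}
\begin{proof}
Assume (1), and let $D'\subset D(W)$ have rank $r$. Lemma \ref{line} applied to $\det D'\subset D(\bigwedge^rW)$ gives $\nu(D')\in V$. In particular both $\nu(D(W))$ and its inverse $\nu(D(W^\vee))$ lie in $V$. This proves (2), and (2) implies (3).

Assume (3), and let $\calW$ be the class of $W$ for which $D(W)$ is weakly admissible. It is closed under direct summands by definition, and under sums, tensor products and duals by Corollary \ref{tensor}. Decompose $W_0$ into eigenspaces for the maximal central torus of $G$. These lie in $\calW$, and their determinants span $X^*(G)\otimes\bQ$ because the kernel is finite. So $\nu(D(\chi))\in V^\times$ for all characters $\chi$ of $G$, and hence $\nu(D(W))\in V^\times$ for all $W$. It follows that $\calW$ is closed under subrepresentations, and by duality under quotients. Therefore $\calW$ contains every representation of the image $G'$ of $G$ in $\GL(W_0)$.

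Let $\chi$ be a dominant character of $P$. As $G\to G'$ is an isogeny, a positive multiple $m\chi$ comes from a dominant character of the image $P'$ of $P$. Let $W$ be the irreducible representation of $G'$ with this highest weight. Its highest weight line is stable under $P'$. So $D_P(\chi)^{\otimes m}$ is a subobject of $D(W)$ for every reduction $D_P$, and $\nu(D_P(\chi))\in V$.
\end{proof}

\subsection{Existence of models}
Let $\calO=\kappa[[u]]$ and $L=\kappa((u))$, with $\kappa\supset\bF$ perfect, and keep the notation $F=\bfA_\kappa$. The $u$-adic completion of $\bfA_{\calO}$ is $F[[u]]$. We let $\Sigma$ act coefficientwise on $\overline F[[u]]$ and $\overline F((u))$, compatibly with the actions of $\varphi$ and $\Gamma$ on $\bfA_{\calO}$. The map
\begin{equation}\label{cover}
\bfA_{\calO}\longrightarrow\bfB\times\overline F[[u]]
\end{equation}
is faithfully flat, since each factor of $\bfA_{\calO}$ is a principal ideal domain in which $u$ is prime.

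The proof below descends the $G$-structure one representation at a time, as is done for formal objects in \cite[\S2.3]{Min24}. It also uses the familiar fact that a rational point of the building becomes hyperspecial after a ramified extension (cf.\ \cite{Lar95}).

\begin{thm}\label{main-G}
An object $D\in\calX_G(L)$ extends over the valuation ring of a finite extension $L'/L$ if and only if it is weakly admissible. In this case one can take $L'=\kappa((u^{1/e}))$ for some $e\geq1$.
\end{thm}
\begin{proof}
Necessity follows from Propositions \ref{necessary} and \ref{wa-G}. Assume that $D$ is weakly admissible.

\textbf{Step 1:} \emph{a bounded cocycle.} By Proposition \ref{wa-G} and Theorem \ref{main-dvr}, every $D(W)$ has a model. By Lemma \ref{ff}, $W\mapsto D(W)^{\bd}$ is an exact tensor functor. So it defines a $G$-torsor over $\bfB$ with actions of $\varphi$ and $\Gamma$.

Each factor of $\overline F((u))$ is a complete discretely valued field with algebraically closed residue field. Over such a field, torsors under connected reductive groups are trivial, by Steinberg's theorem as extended in \cite[8.6]{BS68}. Fix a trivialisation. Then $\Sigma$ acts on $D(W)^{\bd}\otimes_{\bfB}\overline F((u))=W\otimes\overline F((u))$ by $x\mapsto c_\tau\tau(x)$, for a cocycle $c_\tau\in G(\overline F((u)))$ which does not depend on $W$.

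Put $\Lambda(W)=W\otimes\overline F[[u]]$. Let $M$ be a model of $D(W)$ and put $\overline M=M\otimes\overline F[[u]]$. For some $n$ we have
\begin{equation}\label{sandwich}
u^n\overline M\subset\Lambda(W)\subset u^{-n}\overline M .
\end{equation}
As $c_\tau\tau(\overline M)=\overline M$ and $\tau(\Lambda(W))=\Lambda(W)$, we get $c_\tau^{\pm1}\Lambda(W)\subset u^{-2n}\Lambda(W)$ for all $\tau$. Taking $W$ faithful, we see that the set of all $c_\tau$ is bounded.

\textbf{Step 2:} \emph{an integral cocycle.} Let $\calB$ be the product of the extended Bruhat--Tits buildings of the split group $G$ over the factors of $\overline F((u))$ (cf.\ \cite{BT72}). It is the product of a polysimplicial complex and a Euclidean space. The group $G(\overline F((u)))\rtimes\Sigma$ acts on it by isometries which respect this structure. The standard point $x_0$ is fixed by $\Sigma$, and its stabiliser in $G(\overline F((u)))$ is $G(\overline F[[u]])$.

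The twisted action $x\mapsto c_\tau\tau(x)$ has a bounded orbit by Step 1. So it has a fixed point, by the Bruhat--Tits fixed point theorem \cite[3.2.4]{BT72}. On the polysimplicial factor, replace this point by the barycentre of its facet. On the Euclidean factor, the orbit of $x_0$ is a bounded subset of a lattice of rational points, so it is finite, and we take its barycentre. We obtain a fixed point of the form $g(x_0+\lambda)$, with $g\in G(\overline F((u)))$ and $\lambda\in X_*(\mathsf T)^f\otimes\bQ$.

Choose $e$ such that $e\lambda$ is integral. The building $\calB$ embeds equivariantly in the building over $\overline F((u^{1/e}))$, where $x_0+\lambda$ is a translate of $x_0$ by an element of $\mathsf T(\overline F((u^{1/e})))$. Replace $u$ by $u^{1/e}$. The fixed point is now $g'x_0$ for some $g'\in G(\overline F((u)))$, so $g'^{-1}c_\tau\tau(g')$ fixes $x_0$. After changing the trivialisation, we have $c_\tau\in G(\overline F[[u]])$ for all $\tau$. Thus each $\Lambda(W)$ is stable under the twisted action.

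\textbf{Step 3:} \emph{descent.} Define
\[
\calM(W)=D(W)^{\bd}\cap\Lambda(W).
\]
This is an $\bfA_{\calO}$-submodule of $D(W)$, stable under $\varphi$ and $\Gamma$, and functorial in $W$. Choose $M$ and $n$ as in \eqref{sandwich}, for the new trivialisation. The quotient $E=u^{-n}M/u^nM$ is a finite free $F$-module with a semilinear $\Gamma$-action and an isomorphism $\varphi^*E\cong E$. The submodule $\Lambda(W)/u^n\overline M$ of $E\otimes_F\overline F$ is $\Sigma$-stable. By Lemma \ref{descent} applied to a Grassmannian of $E$, it equals $E'\otimes_F\overline F$ for an $F$-submodule $E'\subset E$. Then $\calM(W)$ is the preimage of $E'$ in $u^{-n}M$. So it is finite free over $\bfA_{\calO}$, and
\[
\calM(W)[1/u]=D(W)^{\bd},\qquad\calM(W)\otimes\overline F[[u]]=\Lambda(W).
\]
Checking after the base change \eqref{cover}, we see that $\varphi^*\calM(W)\to\calM(W)$ is bijective, and that $\calM$ is exact and commutes with tensor products. The action of $\Gamma$ is continuous because it is so on $D(W)$. Hence $\calM\in\calX_G(\calO)$ extends $D$.
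\end{proof}

\subsection{Uniqueness of the limit}
The category $\Mod^{\varphi,\Gamma}(\bfA_{\bF})$ is tensor equivalent to that of continuous finite-dimensional $\bF$-representations of $G_K$ (cf.\ \cite[\S3.6]{EG23}). So the objects of $\calX_G(\bF)$ are the continuous homomorphisms $\bar\rho:G_K\to G(\bF)$, up to conjugacy. Such a $\bar\rho$ factors through a finite quotient $\Delta$. Its semisimplification $\bar\rho^{\,\sss}$ is the unique closed $G$-orbit in the closure of the orbit of $\bar\rho$ in the affine scheme $\Hom(\Delta,G)$.

The next argument is a version of the Brauer--Nesbitt theorem, in the form familiar from S-completeness \cite{AHH23}.

\begin{prop}\label{unique}
Let $\calO=\bF[[u]]$. If $\calM,\calM'\in\calX_G(\calO)$ have isomorphic generic fibres, then their special fibres have the same semisimplification.
\end{prop}
\begin{proof}
Identify the two generic fibres with $D$. For $W\in\Rep(G)$, both $M=\calM(W)$ and $M'=\calM'(W)$ are lattices in $D(W)^{\bd}$, by Lemma \ref{ff}. Let $\Fil^i(M/uM)$ be the image of $M\cap u^iM'$, and filter $M'/uM'$ in the same way with the roles exchanged. These are finite filtrations by $(\varphi,\Gamma)$-submodules, functorial in $W$. Multiplication by $u^{-i}$ gives an isomorphism
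\[
\gr^i(M/uM)=\frac{M\cap u^iM'}{(M\cap u^{i+1}M')+(uM\cap u^iM')}\ \xrightarrow{\ \sim\ }\ \gr^{-i}(M'/uM').
\]

The construction commutes with the flat base change to $\overline F[[u]]$, where both torsors are trivial. By the Cartan decomposition, we may choose the trivialisations so that on each factor they differ by $\mu(u)$ for a cocharacter $\mu$. The two filtrations are then defined by $\mu^{\pm1}$. So they are exact and compatible with tensor products, and the displayed maps form an isomorphism of tensor functors between the total graded objects.

Let $\bar\rho$ be the special fibre of $\calM$. We have obtained a $G_K$-stable exact tensor filtration on the forgetful functor of $\Rep(G)$. It is split by a cocharacter $\lambda$ of $G$ (cf.\ \cite[IV.2]{Saa72}). The graded object is $\lim_{t\to0}\lambda(t)\bar\rho\lambda(t)^{-1}$, which has the same semisimplification as $\bar\rho$. The same holds for $\calM'$, and the two graded objects are isomorphic.
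\end{proof}

\subsection{Change of group and change of field}
Let $\iota:H\to G$ be a homomorphism of connected reductive groups over $\bF$ with finite kernel, and let $K'/K$ be a finite extension. We now keep the field in the notation. The extension $\bfE_{K'}/\bfE_K$ is finite and separable, and $\bfA_{K',R}=\bfE_{K'}\otimes_{\bfE_K}\bfA_{K,R}$. Extension of scalars and of the structure group defines a morphism
\[
\pi:\calX_{K,H}\longrightarrow\calX_{K',G},
\]
which sends $\bar r$ to $\iota\circ\bar r|_{G_{K'}}$ on $\bF$-points.

By \cite[Theorem 1.2]{Min24}, both sides are formal algebraic stacks locally of finite presentation. So their underlying reduced stacks are algebraic and locally of finite type over $\bF$. Their diagonals are affine and of finite type. Indeed, for a faithful representation $W$, an isomorphism $D_1(W)\cong D_2(W)$ respects the $G$-structures if and only if certain Laurent series vanish, and this is a closed condition on the coefficient ring.

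\begin{thm}\label{closed}
\begin{enumerate}
\item Let $L=\kappa((u))$ with $\kappa\supset\bF$ perfect. An object $D\in\calX_{K,H}(L)$ extends over the valuation ring of a finite extension of $L$ if and only if $\pi(D)$ does.
\item Let $\calZ\subset\calX_{K,H,\red}$ be an integral closed substack, and let $\bar\rho\in\calX_{K',G}(\bF)$ lie in the closure of $\pi(\calZ)$. Then there is $\bar r\in\calZ(\bF)$ with $\pi(\bar r)^{\sss}\cong\bar\rho^{\,\sss}$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), one direction is clear. For the other, we may enlarge $L$ and assume that $\pi(D)$ extends over $\calO$. Let $W$ be a faithful representation of $G$, and regard it as a representation of $H$ with finite kernel. Then $D(W)\otimes\bfA_{K',L}$ has a model over $\bfA_{K',\calO}$. Since $\bfE_{K'}/\bfE_K$ is separable, this model is also an \'etale $\varphi$-module over $\bfA_{K,\calO}$, and its generic fibre contains $D(W)$. By Proposition \ref{necessary}, $\nu$ is integral on every subobject of $D(W)_{\overline L}$. The same holds for $W^\vee$, so $D(W)_{\overline L}$ is weakly admissible. Now apply Proposition \ref{wa-G} and Theorem \ref{main-G}.

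For (2), choose a smooth morphism $U\to\calZ$ with $U$ affine and nonempty. Its image is dense. Choose a smooth morphism $U'\to\calX_{K',G,\red}$ with $U'$ affine, and a point $x\in U'(\bF)$ above $\bar\rho$. The fibre product $U''=U\times_{\calX_{K',G}}U'$ is a scheme of finite type. Since smooth morphisms are open, $x$ lies in the closure of the image of $U''\to U'$. This image is constructible. By choosing a curve through $x$ and lifting it after a finite cover, we find a morphism $\Spec(\bF[[u]])\to U'$ which sends the closed point to $x$, and whose generic point lifts to $U''$.

We obtain $D\in\calZ(\bF((u)))$ such that $\pi(D)$ has a model with special fibre $\bar\rho$. By (1), after a finite extension $D$ has a model $\calM$. Its special fibre $\bar r$ lies in $\calZ$, because $\calZ$ is closed. Now $\pi(\calM)$ is a second model of $\pi(D)$, and Proposition \ref{unique} gives $\pi(\bar r)^{\sss}\cong\bar\rho^{\,\sss}$.
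\end{proof}

\end{document}
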